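\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\Han}{\mathrm H}
\newcommand{\Surv}{\mathrm{Surv}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Good}{\mathrm{Good}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Randomly layered Ising model and the golden mean]{Magnetization in the randomly layered zig-zag Ising model and the golden mean exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chelkak, Hongler and Mahfouf expressed the magnetization $M_m$ of the zig-zag layered Ising model as a ratio of Hankel determinants. We turn their formula into a subtraction-free sum over forests and deduce a necessary and sufficient condition for $M_m\to0$, valid for arbitrary interaction constants. For i.i.d. layers with exponential moments we prove D.~S.~Fisher's predictions in the form of exact asymptotics. With $\gamma=(3-\sqrt5)/2$, the averaged spontaneous magnetization is asymptotic to a constant times $(\beta-\beta_c)^\gamma$, and at criticality the average of $M_m$ is asymptotic to a constant times $m^{-\gamma/2}$. In contrast, $-m^{-1/2}\log M_m$ converges in law at criticality to a positive random variable, universal up to scale.
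\end{abstract}

\maketitle

\section{Introduction}

The planar Ising model whose interaction constants are random, but constant along one lattice direction, was introduced by McCoy and Wu~\cite{MW}. Its free energy and its boundary magnetization~\cite{McCoy} are governed by products of random $2\times2$ matrices. The magnetization in the bulk is much less accessible, since it is given by a determinant of growing size with no Toeplitz structure. Using a non-rigorous renormalization procedure for the associated quantum spin chain, Fisher~\cite{F92,F95} predicted that the disorder replaces the Onsager--Yang exponent $\frac18$ by
\[
\gamma:=\tfrac12(3-\sqrt5)=0.381\ldots
\]
According to the same theory, the critical magnetization at distance $m$ from a `$+$' boundary is of order $m^{-\gamma/2}$ on average, while its logarithm is of order $-\sqrt m$ in a typical sample; see~\cite{IM} for a survey.

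The mathematical work on this model has concentrated on the Lyapunov exponent entering the free energy; see~\cite{CGG,GG,CGGH} and references therein. Fisher's picture has also been justified for the classical random field Ising chain~\cite{CGH}. The number $\gamma$ itself is known rigorously in another context. Fisher, Le Doussal and Monthus~\cite{FLM} found it as a persistence exponent for Sinai's walk and pointed out the analogy with the magnetization (see also~\cite{RI}). Cheliotis~\cite{Ch} proved the corresponding statement about the valleys of a Brownian motion, and Devulder~\cite{Dev} obtained the exponent $\gamma+o(1)$ for additive functionals of Sinai's walk. We are not aware of an earlier proof of Fisher's predictions for the bulk magnetization of an Ising model.

Our starting point is the main theorem of Chelkak, Hongler and Mahfouf~\cite{CHM}, who asked for a criterion for the decay of their determinants, with the random model in mind. We strengthen this theorem in three directions:
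\begin{itemize}
\item a subtraction-free formula, two-sided bounds and a decay criterion for arbitrary layers: Theorem~\ref{thm:forest};
\item exact asymptotics of all moments of the critical and of the spontaneous magnetization for i.i.d. layers: Theorem~\ref{thm:average};
\item a limit law for the critical magnetization in a typical sample: Theorem~\ref{thm:typical}.
\end{itemize}

Let us recall the setup of~\cite{CHM}. Spins live on the columns $\mathrm C_0,\mathrm C_1,\dots$ of a half-plane of the $\frac\pi4$-rotated square grid, with `$+$' boundary conditions on $\mathrm C_0$ and at infinity. All edges between $\mathrm C_{k-1}$ and $\mathrm C_k$ carry the interaction constant $J_k>0$. We write $\exp[-2\beta J_k]=\tan\frac12\theta_k$ and denote by $M_m$ the expectation of a spin in $\mathrm C_{2m}$. Put
\begin{equation}\label{eq:c}
c_{2k-1}:=\cos\theta_{2k-1}\cos\theta_{2k},\qquad c_{2k}:=\sin\theta_{2k}\sin\theta_{2k+1}.
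\end{equation}
Let $D$ be the lower bidiagonal matrix with $D_{k,k}=c_{2k-1}$ and $D_{k+1,k}=-c_{2k}$, and let $\nu$ be the spectral measure of the Jacobi matrix $J:=DD^\top$ at the first basis vector. Denote by $P_m$ the projector onto the first $m$ coordinates and by $\Han_m[\,\cdot\,]$ the $m\times m$ Hankel determinant of the moments of a measure. Then~\cite[Theorem~1.1]{CHM} states that, for all $\theta_k\in(0,\frac\pi2)$,
\begin{equation}\label{eq:CHM}
M_m\ =\ \frac{\det P_mJ^{1/2}P_m}{\det P_mDP_m}\ =\ \frac{\Han_m[\lambda^{1/2}\nu]}{(\Han_m[\nu]\,\Han_m[\lambda\nu])^{1/2}}\,.
\end{equation}
Apart from Griffiths' monotonicity, this is the only fact about the Ising model that we use.

Let $\pi_n$ and $\widehat\pi_n$ be the monic orthogonal polynomials of $\nu$ and $\lambda\nu$. Let $\lambda_1,\dots,\lambda_m$ be the zeros of $\pi_m$, put $\rho_j:=\widehat\pi_{m-1}(\lambda_j)/\pi'_m(\lambda_j)$, and set
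\begin{equation}\label{eq:p-hankel}
p(z)=p_m(z):=1-\frac{\Han_m[(\lambda+z)\nu]\,\Han_m[\lambda(\lambda+z)^{-1}\nu]}{\Han_m[\nu]\,\Han_m[\lambda\nu]},\qquad z>0.
\end{equation}
We will see that $\rho_j>0$ and $0<p<1$. For $1\le i\le m$ and $0\le j\le m$ define
\begin{equation}\label{eq:K}
K_{ij}:=\frac1\pi\int_0^\infty\frac{\sqrt{\lambda_iz}}{\lambda_i+z}\,q_j(z)\frac{dz}z,\qquad
q_0:=1-p,\quad q_j:=p\cdot\frac{\rho_j/(\lambda_j+z)}{\sum_l\rho_l/(\lambda_l+z)}\,.
\end{equation}
We call a map $f:\{1,\dots,m\}\to\{0,\dots,m\}$ a \emph{forest} if the iterates of every point reach $0$.

\begin{theo}\label{thm:forest}
Let $K_m:=(K_{ij})_{i,j=1}^m$ and $\Lambda_m:=-\log(1-\sup_{z>0}p_m(z))$. For all $\theta_1,\theta_2,\ldots\in(0,\frac\pi2)$ and $m\ge1$,
\begin{equation}\label{eq:forest}
M_m\ =\ \det(I-K_m)\ =\ \sum_{f\ \mathrm{forest}}\ \prod_{i=1}^mK_{i,f(i)}
\end{equation}
and
\begin{equation}\label{eq:two-sided}
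\max\{\tr K_m,\tfrac12\Lambda_m\}\ \le\ -\log M_m\ \le\ (1+\Lambda_m)\tr K_m .
\end{equation}
In particular, $\liminf M_m=0$ if and only if $\tr K_m+\Lambda_m$ is unbounded, and $M_m\to0$ if and only if $\tr K_m+\Lambda_m\to\infty$.
\end{theo}

The last assertion answers the question from~\cite[Section~1]{CHM} mentioned above, with a criterion phrased in terms of the orthogonal polynomials of $\nu$.

Now let $J_k$ be i.i.d. non-constant random variables. We denote the average over them by $\E$ and assume that
\begin{equation}\label{eq:moments}
\E[J_1^{-\varepsilon}+e^{\varepsilon J_1}]<\infty\quad\text{for some }\varepsilon>0.
\end{equation}
Put $\xi_\beta(x):=2\log\sinh(2\beta x)$, so that $\xi_\beta(J_k)=2\log\cot\theta_k$. Let $\beta_c$ be the unique root of the equation $\E\,\xi_\beta(J_1)=0$ and let $\varsigma^2$ be the variance of $\xi_{\beta_c}(J_1)$. The \emph{spontaneous magnetization} $M_\infty$ is the expectation of a given spin in the `$+$' state of the full-plane model with i.i.d. constants $(J_k)_{k\in\mathbb Z}$. Our main result is the following.

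\begin{theo}\label{thm:average}
There are universal constants $\cC_1,\cC_2>0$ with the following property. Under the assumption~\eqref{eq:moments}, for each $s>0$ there exists $\cA_s\in(0,\infty)$, depending only on $s$ and on the law of $J_1$, such that
\begin{align}
\E[M_m^s]\ &\sim\ \cC_1\cA_s\cdot(\varsigma^2m)^{-\gamma/2}&&\text{for }\beta=\beta_c,\ m\to\infty,\label{eq:crit}\\
\E[M_\infty^s]\ &\sim\ \cC_2\cA_s\cdot\big(2\varsigma^{-2}\,\E\,\xi_\beta(J_1)\big)^{\gamma}&&\text{as }\beta\downarrow\beta_c.\label{eq:spont}
\end{align}
Thus $\E M_\infty\sim\mathrm{const}\cdot(\beta-\beta_c)^\gamma$ as $\beta\downarrow\beta_c$, and $M_\infty=0$ a.s. for $\beta\le\beta_c$. Moreover, uniformly in $m\ge1$ and $\beta\in[\beta_c,\beta_c+1]$,
\begin{equation}\label{eq:cross}
\E[M_m^s]\ \asymp\ (m^{-1/2}+\beta-\beta_c)^\gamma .
\end{equation}
\end{theo}

\begin{rem}
The disorder is not assumed to be weak or strong. The same amplitude $\cA_s$ enters~\eqref{eq:crit} and~\eqref{eq:spont}, so the ratio of the two prefactors is universal. The exponent does not depend on $s$ because the averages are dominated by rare samples in which the magnetization is of order one.
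\end{rem}

\begin{theo}\label{thm:typical}
Assume only that $J_k$ are i.i.d. and that $\xi_\beta(J_1)$ has mean zero and variance $\varsigma^2\in(0,\infty)$. Then $-(2m\varsigma^2)^{-1/2}\log M_m$ converges in law to a random variable $\Xi\in(0,\infty)$ whose distribution does not depend on the law of $J_1$.
\end{theo}

The variable $\Xi$ is a minimal spanning forest functional of two Brownian motions, described in Section~\ref{sc:typical}. We do not compute its density, nor the amplitudes $\cA_s$. We also work with the zig-zag geometry throughout and do not treat the unrotated grid of~\cite{MW}.

In Section~\ref{sc:forest} we prove Theorem~\ref{thm:forest} and a comparison principle, and we relate $p$ to the partial sums of $\log\cot\theta_k$. In Section~\ref{sc:brownian} we solve the persistence problem that produces $\gamma$. Theorem~\ref{thm:average} is proved in Section~\ref{sc:average} and Theorem~\ref{thm:typical} in Section~\ref{sc:typical}.

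\section{Forest formula and deterministic estimates}\label{sc:forest}

In this section the interaction constants are arbitrary. We show that $M_m$ depends only on the two Weyl functions seen from the column $\mathrm C_{2m}$, and that it is monotone in each of them.

\subsection{Cutting the half-plane along a column}
Let $\cR$ be the set of functions $R(z)=\int(\lambda+z)^{-1}\rho(d\lambda)$, $z>0$, where $\rho\ne0$ is a finite measure with compact support in $[0,\infty)$. Let $\cR_0\subset\cR$ correspond to measures supported on a finite subset of $(0,\infty)$. Given $R_-=\sum_{j=1}^N\rho_j/(\lambda_j+z)\in\cR_0$ and $R_+\in\cR$, put
\begin{equation}\label{eq:p-R}
p(z):=\frac{zR_-(z)R_+(z)}{1+zR_-(z)R_+(z)},\qquad \cM(R_-,R_+):=\det(I-K),
\end{equation}
where $K=(K_{ij})_{i,j=1}^N$ is given by~\eqref{eq:K}. Note that $\cM(tR_-,t^{-1}R_+)$ does not depend on $t>0$.

Since $\sum_{j=0}^NK_{ij}=1$, the matrix-tree theorem (e.g., see~\cite{Cha}) gives
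\begin{equation}\label{eq:tree}
\textstyle\cM(R_-,R_+)=\sum_{f\ \mathrm{forest}}\prod_{i=1}^NK_{i,f(i)}>0.
\end{equation}
The matrix $(\rho_i\lambda_i^{-1/2}K_{ij})$ is the integral of $p$ against a family of symmetric non-negative rank one matrices that depend only on $R_-$. Hence $K$ is self-adjoint for the scalar product with weights $\rho_i\lambda_i^{-1/2}$, and it increases as an operator when $p$ increases and $R_-$ is fixed. Its row sums are at most $\sup p$, so
\begin{equation}\label{eq:Kbound}
0\le K\le(\sup p)\cdot I .
\end{equation}

Let $(c_k)$ be a bounded sequence of positive numbers, either infinite or of odd length greater than $2m$, and define $D$ and $J$ as in the introduction. Write $P=P_m$ and
\[
D=\left[\begin{array}{cc}D_-&0\\-c_{2m}\,e_+e_-^\top&D_+\end{array}\right],\qquad
\begin{array}{l}r_-(z):=\langle e_-,(D_-^\top D_-+z)^{-1}e_-\rangle,\\[2pt]
r_+(z):=\langle e_+,(D_+D_+^\top+z)^{-1}e_+\rangle.\end{array}
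\]
Here $D_-$ has size $m\times m$, $e_-$ is the last basis vector of the first block, and $e_+$ is the first basis vector of the second block. Clearly, $r_-\in\cR_0$ and $r_+\in\cR$.

\begin{prop}\label{prop:det}
One has $\det PJ^{1/2}P/\det D_-=\cM(r_-,c_{2m}^2r_+)$.
\end{prop}
\begin{proof}
Let $A:=D_-^\top D_-$. Using $I-D_+(D_+^\top D_++z)^{-1}D_+^\top=z(D_+D_+^\top+z)^{-1}$ in the Schur complement formula, and then inverting a rank one perturbation, we get
\begin{align}
P(D^\top D+z)^{-1}P&=\big(A+z+c_{2m}^2zr_+\,e_-e_-^\top\big)^{-1}\label{eq:schur}\\
&=(A+z)^{-1}-\frac{p}{r_-}\,(A+z)^{-1}e_-e_-^\top(A+z)^{-1}.\notag
\end{align}
Since $PD=PDP$, we have
\begin{equation}\label{eq:PJP}
PJ(J+z)^{-1}P=D_-\,P(D^\top D+z)^{-1}P\,D_-^\top .
\end{equation}
Integrating~\eqref{eq:PJP} against $\pi^{-1}z^{-1/2}dz$ over $(0,\infty)$ gives $PJ^{1/2}P=D_-(A^{-1/2}-Q)D_-^\top$, where $Q$ is the integral of the rank one term in~\eqref{eq:schur}. The ratio in question is therefore $\det(I-A^{1/2}Q)$. Choose an orthonormal eigenbasis of the Jacobi matrix $A$ in which $e_-=(\rho_j^{1/2})_j$. In this basis $A^{1/2}Q$ has entries $\rho_i^{1/2}K_{ij}\rho_j^{-1/2}$, so it is similar to $K$.
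\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
We first identify the data of Proposition~\ref{prop:det}, for the sequence~\eqref{eq:c}, with those of the introduction. The matrix $A$ has the same characteristic polynomial $\pi_m$ as $D_-D_-^\top=PJP$. Its upper left block of size $m-1$ is also a block of $D^\top D$, whose spectral measure is $c_1^{-2}\lambda\nu$. Cramer's rule gives $\langle e_-,(\lambda-A)^{-1}e_-\rangle=\widehat\pi_{m-1}(\lambda)/\pi_m(\lambda)$, which identifies $\lambda_j$ and $\rho_j$. By~\eqref{eq:schur} and~\eqref{eq:PJP},
\[
1-p=\det(A+z)\det P(D^\top D+z)^{-1}P=\frac{\det P(J+z)P\cdot\det PJ(J+z)^{-1}P}{\det PJP}\,.
\]
This is~\eqref{eq:p-hankel}, because $\det Pg(J)P=\Han_m[g\nu]/\Han_m[\nu]$ for continuous $g$ (use the basis $1,\dots,\lambda^{m-1}$ of the range of $P$ in $L^2(\nu)$). Now~\eqref{eq:forest} follows from~\eqref{eq:CHM}, Proposition~\ref{prop:det} and~\eqref{eq:tree}.

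By Heine's formula, $m!\,\Han_m[g\nu]=\int\prod_{i<j}(x_i-x_j)^2\prod_ig(x_i)\nu(dx_i)$. The Cauchy--Schwarz inequality thus gives $\Han_m[\lambda^{1/2}\nu]^2\le\Han_m[(\lambda+z)\nu]\,\Han_m[\lambda(\lambda+z)^{-1}\nu]$, that is,
\begin{equation}\label{eq:CS}
M_m^2\le1-p_m(z)\quad\text{for all }z>0.
\end{equation}
Hence $\frac12\Lambda_m\le-\log M_m<\infty$. By~\eqref{eq:Kbound} and convexity, each eigenvalue $x$ of $K_m$ satisfies
\[
x\le-\log(1-x)\le x\Lambda_m/(1-e^{-\Lambda_m})\le(1+\Lambda_m)x .
\]
Summing over the eigenvalues completes the proof of~\eqref{eq:two-sided}.
\end{proof}

\subsection{Comparison principle}
\begin{prop}\label{prop:compare}
Let $R_-,\widetilde R_-\in\cR_0$ and $R_+,\widetilde R_+\in\cR$ satisfy $\widetilde R_\pm\le R_\pm$ on $(0,\infty)$.

\smallskip\noindent (i) One has $\cM(R_-,R_+)\le\cM(\widetilde R_-,\widetilde R_+)$. If $\widetilde R_+\in\cR_0$, the difference is at most $\frac1{2\pi}\int_0^\infty(p-\widetilde p)\frac{dz}z$.

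\smallskip\noindent (ii) If $R_-$ has $N$ poles and $t\ge1$, then $\cM(tR_-,R_+)\ge t^{-N}\cM(R_-,R_+)$.
\end{prop}
\begin{proof}
We first show that $\cM$ is symmetric on $\cR_0\times\cR_0$. Each element of $\cR_0$ is a multiple of the Weyl function of a finite positive definite Jacobi matrix. By the Cholesky factorization, each pair in $\cR_0\times\cR_0$ therefore has the form $(tr_-,t^{-1}c_{2m}^2r_+)$ for some $m$ and some finite sequence $(c_k)$. The matrix $U:=D^{-1}J^{1/2}$ is orthogonal with determinant $1$, and Proposition~\ref{prop:det} says that $\cM=\det PUP$. Reversing the sequence $(c_k)$ exchanges $r_-$ and $r_+$, and replaces $D$ and $U$ by their transposes written in the reversed basis. The symmetry follows, since complementary principal minors of $U$ are equal.

(i) Suppose that $\widetilde R_-=R_-$, so that $0\le\widetilde K\le K\le I$. For $K'$ on the segment from $\widetilde K$ to $K$, the adjugate of $I-K'$ lies between $0$ and $I$. Differentiating the determinant along this segment gives
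\[
0\le\det(I-\widetilde K)-\det(I-K)\le\tr(K-\widetilde K)\le\frac1{2\pi}\int_0^\infty(p-\widetilde p)\frac{dz}z,
\]
where we used $\sqrt{\lambda z}/(\lambda+z)\le\frac12$. If $\widetilde R_+\in\cR_0$, we apply this to replace $R_+$ by $\widetilde R_+$ and then, by symmetry, to replace $R_-$ by $\widetilde R_-$; the two bounds add up to the required one. Monotonicity in the first argument extends to all $\widetilde R_+\in\cR$, because $\widetilde R_+$ is a pointwise limit of elements of $\cR_0$ and dominated convergence applies in~\eqref{eq:K}.

(ii) Replacing $R_-$ by $tR_-$ increases $q_j$ for $j\ge1$ and decreases $q_0$ by a factor of at most $t$. The claim follows from~\eqref{eq:tree}.
\end{proof}

\subsection{Continued fractions and the potential}
Given angles $\vartheta_1,\vartheta_2,\ldots\in(0,\frac\pi2)$, define the \emph{potential} $W_j:=\sum_{i=1}^j2\log\cot\vartheta_i$, and let
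\[
w_j:=e^{W_{j-1}}+e^{W_j}\ \ \text{for odd }j,\qquad w_j:=e^{-W_{j-1}}+e^{-W_j}\ \ \text{for even }j.
\]
Consider the Stieltjes continued fractions
\[
Y^{(n)}(z):=w_1+\cfrac1{zw_2+\cfrac1{w_3+\dots+\cfrac1{zw_{2n}}}}\ .
\]
They decrease in $n$ to a limit $Y^{(\infty)}\ge w_1\ge1$. Put $x_j:=(-1)^{j-1}\log w_j$; this number is within $\log2$ of $W_{j-1}$ or of $W_j$. Finally, let
\[
y^{(n)}(v):=\min_{1\le k\le n}\max\{x_1,x_3,\dots,x_{2k-1},\,v+x_{2k}\},\qquad
\Sigma_n:=\sum_{k=1}^nw_{2k-1}\cdot\sum_{k=1}^nw_{2k}.
\]

\begin{lem}\label{lem:cf}
For $v\in\mathbb R$, $z=e^{-v}$, $n<\infty$ and $n\le n'\le\infty$, one has
\[
|\log Y^{(n)}(z)-y^{(n)}(v)|\le\log(n+1),\qquad 1\le\frac{Y^{(n)}(z)}{Y^{(n')}(z)}\le1+\frac1{z\Sigma_n},\qquad\Sigma_n\ge n^2 .
\]
\end{lem}
\begin{proof}
The fraction increases in the odd $w_j$ and decreases in the even ones. With the convention $w_{2n+1}=\infty$, this gives
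\[
Y^{(n)}\le\sum_{l\le k}w_{2l-1}+\frac1{zw_{2k}}\ \ (k\le n),\qquad
\frac1{Y^{(n)}}\le z\sum_{l<k}w_{2l}+\frac1{w_{2k-1}}\ \ (k\le n+1).
\]
In the first bound take the $k$ that attains the minimum in $y^{(n)}$. In the second take the smallest $k$ with $x_{2k-1}\ge y^{(n)}$; then $v+x_{2l}\ge y^{(n)}$ for all $l<k$. This proves the first claim.

Let $\mathsf A_j/\mathsf B_j$ be the convergent with $j$ partial quotients. All later convergents lie between $\mathsf A_{2n-1}/\mathsf B_{2n-1}$ and $\mathsf A_{2n}/\mathsf B_{2n}=Y^{(n)}$, and the ratio of these two is $1+(\mathsf A_{2n-1}\mathsf B_{2n})^{-1}$. The three-term recurrence gives $\mathsf A_{2k},\mathsf B_{2k-1}\ge1$, hence $\mathsf A_{2n-1}\ge\sum_{k\le n}w_{2k-1}$ and $\mathsf B_{2n}\ge z\sum_{k\le n}w_{2k}$. This proves the second claim. The third follows from $w_{2k-1}w_{2k}\ge1$ and the Cauchy--Schwarz inequality.
\end{proof}

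Take $\vartheta^+_j=\theta_{2m+j}$ and $\vartheta^-_j=\theta_{2m+1-j}$. Then~\eqref{eq:c} reads $w_1^+w_1^-=c_{2m}^{-2}$ and $w^\pm_jw^\pm_{j+1}=c_{2m\pm j}^{-2}$. On the other hand, the standard expansion of the Weyl function of a Jacobi matrix with zero diagonal is
\[
\omega\,r_\pm(\omega^2)=1\big/\big(\omega+c_{2m\pm1}^2/(\omega+c_{2m\pm2}^2/(\omega+\cdots))\big),
\]
where the fraction for $r_-$ ends with $c_1^2/\omega$. Hence $Y_-^{(m)}=w_1^-/(zr_-)$ and $Y_+^{(\infty)}=w_1^+/(zr_+)$. In particular, $1/(zY^{(n)})\in\cR_0$ for finite $n$.

For two arbitrary sequences $\vartheta^\pm$, we now put
\[
\cM_{m,n}:=\cM\big(1/(zY_-^{(m)}),\,1/(zY_+^{(n)})\big),\qquad m<\infty,\ n\le\infty.
\]
By Proposition~\ref{prop:det}, $\cM_{n,n}$ is a continuous function of $(\vartheta_j^\pm)_{j\le2n}$, and $\cM_{m,\infty}$ is the magnetization with a `$+$' boundary $2m$ columns away. As $m\to\infty$, the latter decreases to the magnetization $\cM_{\infty,\infty}$ of the full-plane `$+$' state.

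\begin{lem}\label{lem:summary}
Let $m\le\infty$, $M:=\cM_{m,\infty}$, $Y_-:=Y_-^{(m)}$, $Y_+:=Y_+^{(\infty)}$ and $p:=(1+zY_-Y_+)^{-1}$. For all $z>0$ and all finite $n\le m$,
\begin{gather}
M^2\le zY_-(z)Y_+(z),\label{eq:up}\\
-\log M\le\frac{1-\log(1-\sup p)}{2\pi}\int_0^\infty p(z)\frac{dz}z,\label{eq:low}\\
0\le\cM_{n,n}-M\le\frac1{2\pi}\int_0^\infty\min\Big\{p(z),\frac2{zn^2}\Big\}\frac{dz}z.\label{eq:local}
\end{gather}
\end{lem}
\begin{proof}
For finite $m$, the function $p$ coincides with~\eqref{eq:p-R}. The first bound follows from~\eqref{eq:CS}. The second follows from~\eqref{eq:two-sided} and $\tr K\le\frac1{2\pi}\int p\,\frac{dz}z$. The third follows from Proposition~\ref{prop:compare}(i), since Lemma~\ref{lem:cf} gives $p-\widetilde p\le1-Y_-Y_+/(Y_-^{(n)}Y_+^{(n)})\le2/(zn^2)$. As $p$ increases with $m$, all three bounds pass to the limit $m\to\infty$.
\end{proof}

\section{A persistence problem for two Brownian motions}\label{sc:brownian}

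In this section we study the event on which the magnetization will turn out to be of order one. It is a variant of the event considered in~\cite{FLM,Ch}, where the exponent $\gamma$ was computed. We need a conditional statement that allows for a drift and a boundary, so we give a self-contained derivation.

\subsection{Maximum before a large drawdown}
Let $\kappa,\mu\ge0$, and let $B_\pm$ be independent Brownian motions started at $0$ with drift $\kappa/2$. Put $\mu_+:=0$ and $\mu_-:=\mu$. Let $\zeta_\pm$ be an independent exponential time of rate $\mu_\pm/2$, which is infinite if $\mu_\pm=0$. Denote by $\overline B_\pm$ the running maximum, by $d_\pm:=\overline B_\pm-B_\pm$ the drawdown, and by $\tau_\pm(u)$ the first time at which $d_\pm=u$. Set
\[
S_\pm(u):=\begin{cases}\overline B_\pm(\tau_\pm(u))&\text{if }\tau_\pm(u)<\zeta_\pm,\\+\infty&\text{otherwise,}\end{cases}\qquad S:=S_++S_-,
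\]
\[
\Surv_u:=\{S(v)\ge v\text{ for all }v\ge u\},\qquad \Delta:=\sup\nolimits_{v\ge0}(v-S(v)).
\]
Let $\cF_u$ be generated by the times $\tau_\pm(u)\wedge\zeta_\pm$, by the paths up to these times, and by any auxiliary randomness independent of $(B_\pm,\zeta_\pm)$. By the strong Markov property, on $\{S(u)<\infty\}$ the conditional law of $(S(v)-S(u))_{v\ge u}$ given $\cF_u$ is deterministic. The same holds for $S_+$ alone.

Let $a_\pm$ and $b_\pm$ solve $f''=\kappa f'+\mu_\pm f$ with $a(0)=b'(0)=1$ and $a'(0)=b(0)=0$. For $\alpha\ge0$, It\^o's formula shows that $e^{-\mu_\pm t/2-\alpha\overline B_\pm}(a_\pm+\alpha b_\pm)(d_\pm)$ is a bounded martingale up to the time $\tau_\pm(u)$. This gives Taylor's formula~\cite{T}, namely $\E[e^{-\alpha S_\pm(u)};S_\pm(u)<\infty]=1/(a_\pm(u)+\alpha b_\pm(u))$. Equivalently,
\begin{equation}\label{eq:density}
\P[S_\pm(u)\in dx]=b_\pm(u)^{-1}e^{-xa_\pm(u)/b_\pm(u)}dx,\qquad0\le x<\infty.
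\end{equation}
Since $b_\pm(u)\ge u$, this density is at most $1/u$.

\subsection{The golden mean exponent}
Fix $(\kappa_0,\mu_0)\ne(0,0)$ and let
\begin{equation}\label{eq:ray}
\kappa=\kappa_0/L,\qquad\mu=\mu_0/L^2 .
\end{equation}
Constants below may depend on $(\kappa_0,\mu_0)$ but not on $L$. Put
\[
h(x,u):=x^{\gamma-2}(x-u)_+\,(x+\gamma(1-\gamma)u)\ \le\ 2x^\gamma .
\]
Since $\gamma^2-3\gamma+1=0$, we have $h(x,u)=(1-u\partial_x)^2x^\gamma$ for $x\ge u$.

\begin{prop}\label{prop:surv}
One has $\Delta>0$ almost surely. There exists $\cC=\cC(\kappa_0,\mu_0)>0$ such that, uniformly in $u,L>0$,
\begin{equation}\label{eq:surv}
\P[\Surv_u\,|\,\cF_u]=\cC L^{-\gamma}h(S(u),u)+O\big((S(u)/L)^{1+\gamma}\big)\quad\text{on }\{S(u)<\infty\}.
\end{equation}
Moreover, for all $E\in\cF_u$,
\begin{equation}\label{eq:survE}
\P[E\cap\Surv_u]\le C\,\P[E]^{1/2}(u/L)^\gamma.
\end{equation}
\end{prop}
\begin{proof}
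By scaling we can assume that $L=1$. Let $\psi(x):=\P[\Delta>x]$ and
\[
\chi_u(x):=\P\big[\sup\nolimits_{v\ge u}(v-S(v)+S(u))>x\ \big|\ S(u)<\infty\big].
\]
The left-hand side of~\eqref{eq:surv} is $1-\chi_u(S(u))$. The function $\chi_u$ is right-continuous. It equals $1$ for $x\le u$, since $S$ is almost surely constant on a right neighborhood of $u$.

For $x\ge u$, the values $v\le u$ do not contribute to the event $\{\Delta>x\}$. Therefore $\psi(x)=\E[\chi_u(x+S(u));S(u)<\infty]$. By~\eqref{eq:density}, the operation $f\mapsto\E[f(\,\cdot+S_\pm(u));S_\pm(u)<\infty]$ on bounded right-continuous functions is inverted by $a_\pm(u)-b_\pm(u)\partial_x$, where $\partial_x$ is the right derivative. It follows that $\psi\in C^1(0,\infty)$, that $\psi'$ has a right derivative everywhere, and that
\begin{equation}\label{eq:chi}
\chi_u(x)=(a_-(u)-b_-(u)\partial_x)(a_+(u)-b_+(u)\partial_x)\psi(x),\qquad x\ge u.
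\end{equation}
Setting $x=u$, we see that $\phi:=1-\psi$ satisfies
\begin{equation}\label{eq:ode}
b_+b_-\phi''-(a_+b_-+a_-b_+)\phi'+a_+a_-\phi=a_+a_--1\quad\text{on }(0,\infty).
\end{equation}
In particular, the right derivative of $\phi'$ is continuous, so $\phi$ is a classical solution.

The functions $a_\pm=1+O(x^2)$ and $b_\pm=x+O(x^2)$ are entire. Thus $0$ is a regular singular point of~\eqref{eq:ode}, with indicial polynomial $X^2-3X+1$. Its roots $\gamma$ and $3-\gamma$ are not integers, and neither is their difference. By the Frobenius method,
\[
\phi(x)=\cC x^\gamma f_1(x)+x^{3-\gamma}f_2(x)+x^2f_3(x)
\]
near $0$, where the $f_i$ are analytic and $f_1(0)=1$. In particular, $\P[\Delta=0]=\phi(0+)=0$.

If $B_->-x$ on $[0,\zeta_-)$, then $S_-(v)\ge v-x$ for all $v$, and hence $\Delta\le x$. The probability of this event gives
\begin{equation}\label{eq:phi-low}
\phi(x)\ge1-e^{-\alpha x},\qquad\alpha=\tfrac12\big(\kappa+\sqrt{\kappa^2+4\mu}\,\big)>0.
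\end{equation}
This excludes $\phi=O(x^2)$, so $\cC>0$. Substituting the expansion of $\phi$ into~\eqref{eq:chi}, we obtain $1-\chi_u(x)=\cC h(x,u)+O(x^{1+\gamma})$ for $u\le x\le1$. This is also true for $x<u$ and for $x>1$, trivially, which proves~\eqref{eq:surv}.

The bound~\eqref{eq:survE} is trivial for $u\ge1$. For $u\le1$, \eqref{eq:density} gives $\P[S(u)=\infty]=O(u^2)$ and $\E[S(u);S(u)<\infty]=O(u)$. Since $\P[\Surv_u|\cF_u]\le\min\{1,CS(u)^\gamma\}$ and $2\gamma<1$, the second moment of this conditional probability is $O(u^{2\gamma})$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{rem}\label{rem:explicit}
For $(\kappa,\mu)=(1,0)$ one has $a_\pm=1$ and $b_\pm=e^x-1$. The only solution of~\eqref{eq:ode} with $\phi(\infty)=1$ is then $(1-e^{-x})^\gamma\,{}_2F_1(\gamma-1,\gamma-1;1;e^{-x})$. By~\eqref{eq:phi-low} and Gauss' summation formula, $\cC(1,0)=\Gamma(\sqrt5)/\Gamma(\frac{1+\sqrt5}2)^2$.
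\end{rem}

\section{Averaged magnetization}\label{sc:average}

In this section we assume~\eqref{eq:moments} and take $\beta\ge\beta_c$ close to $\beta_c$; all constants are uniform in $\beta$. The idea is that the Brownian description can fail at a scale $u$ only with probability close to $u^{-1}$. This is small enough for~\eqref{eq:survE} to be summable over dyadic scales.

\subsection{Embedding of the potential}
Let $\varphi_\kappa(x):=(1-e^{-\kappa x})/\kappa$, with $\varphi_0(x):=x$, be the scale function of $B_\pm$. By~\eqref{eq:moments}, $|\xi_\beta(J_1)|$ has a uniformly bounded exponential moment. The implicit function theorem gives a $C^1$ function $\kappa(\beta)$ with $\kappa(\beta_c)=0$ and $\kappa'(\beta_c)>0$ such that
\begin{equation}\label{eq:kappa}
\E\,\varphi_{\kappa(\beta)}(\xi_\beta(J_1))=0,\qquad\kappa(\beta)\sim2\varsigma^{-2}\,\E\,\xi_\beta(J_1)\ \ \text{as }\beta\downarrow\beta_c .
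\end{equation}
We take $\kappa=\kappa(\beta)$ and use the randomized Skorokhod embedding, independently for the two signs, which we omit from the notation. Let $(J'_j,J''_j)$, $j\ge1$, be i.i.d. pairs with the density
\begin{equation}\label{eq:pairs}
\frac{\varphi_\kappa(\xi_\beta(J''))-\varphi_\kappa(\xi_\beta(J'))}{\E[\varphi_\kappa(\xi_\beta(J_1))_+]}\cdot\mathbf 1\{\xi_\beta(J')<0\le\xi_\beta(J'')\}
\end{equation}
with respect to the law of $(J_1,J_2)$. These pairs are the auxiliary randomness included in $\cF_u$. Let $I_j:=[\xi_\beta(J'_j),\xi_\beta(J''_j)]$. Put $T_0:=0$, and let $T_j$ be the first time $t\ge T_{j-1}$ at which $B(t)-B(T_{j-1})$ is an endpoint of $I_j$.

By~\eqref{eq:kappa} and the gambler's ruin formula, $W_j:=B(T_j)$ has i.i.d. increments distributed as $\xi_\beta(J_1)$. We use $W^\pm$ as the potentials of the sequences $\vartheta^\pm$, so that $\cM_{m,\infty}$ has the law of $M_m$ for all $m\le\infty$.

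The length $|I_1|$ has a uniformly bounded exponential moment. For any drift, the exit time $\tau^*(u)$ of $B$ from $(-u,u)$ has mean at most $u^2$; consequently $\E T_1^2\le2\E|I_1|^4\le C$. By Wald's identities, $\E T_1=\varsigma^2$ at $\beta_c$, and $\E T_1=2\kappa^{-1}\E\,\xi_\beta(J_1)\to\varsigma^2$ as $\beta\downarrow\beta_c$.

It is convenient to place the boundary at a random distance. Let
\[
n_\pm(t):=\min\{n\ge1:T^\pm_{2n}\ge t\},\qquad\mathfrak m:=n_-(\zeta_-)\in\mathbb N\cup\{\infty\},
\]
and let $M$, $Y_\pm$ and $p$ be as in Lemma~\ref{lem:summary} with $m=\mathfrak m$. The continuous counterpart of $y^{(n)}$ is
\begin{equation}\label{eq:y}
y_\pm(v):=\inf_{t<\zeta_\pm}\max\{\overline B_\pm(t),\,v+B_\pm(t)\}.
\end{equation}
For $v\ge0$, the maximum in~\eqref{eq:y} equals $\overline B(t)+v-a$ with $a=\min\{d(t),v\}$, and $\tau(a)\le t$. Therefore,
\begin{equation}\label{eq:yS}
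y_\pm(v)=\inf_{0\le a\le v}(S_\pm(a)+v-a)\ \le\ S_\pm(v).
\end{equation}

From now on, $u$ and $r$ denote powers of $2$ that are at least $2$. Let $\Reg_u$ be the event that, for both signs, $n(\tau^*(u)\wedge\zeta)\le u^3$ and $|I_j|\le\log^2u$ for all $j\le2u^3$.

\begin{lem}\label{lem:reg}
One has $\Reg_u\in\cF_{2u}$ and $\P[\Reg_u^c]\le C/u$. On the event $\Reg_u$,
\[
|\log Y_\pm(e^{-v})-y_\pm(v)|\le C\log^2u\quad\text{for all }0\le v\le u.
\]
\end{lem}
\begin{proof}
Measurability follows from $\tau^*(u)\le\tau(2u)$. If $n(\tau^*(u))>u^3$, then either $\tau^*(u)>\varsigma^2u^3$ or $T_{2u^3}<\varsigma^2u^3$. Both events have probability $O(1/u)$, by the Markov and Chebyshev inequalities. The condition on $|I_j|$ fails with probability $O(u^3e^{-c\log^2u})$.

Write $\tau^*=\tau^*(u)$. The infimum in~\eqref{eq:y} can be restricted to $t\le\tau^*\wedge\zeta$. Indeed, if $B(\tau^*)=u$, then later times do no better than $t=0$, and if $B(\tau^*)=-u$, then they do no better than $t=\tau^*$. Let $n:=n(\tau^*\wedge\zeta)$ and $\eta:=2\log^2u+\log2$. The intervals $[T_{2k-2},T_{2k}]$, $k\le n$, cover $[0,\tau^*\wedge\zeta]$, and each of them meets this segment. On the $k$-th interval, $B$ stays within $\eta$ of both $x_{2k-1}$ and $x_{2k}$. Hence $|y^{(n)}(v)-y(v)|\le\eta$.

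If $\zeta\le\tau^*$, then $Y=Y^{(n)}$. Otherwise, $B$ oscillates by at least $u$ on $[0,T_{2n}]$, so $\Sigma_n\ge e^{u-2\eta}$ and $1\le Y^{(n)}/Y\le1+e^{2\eta}$ by Lemma~\ref{lem:cf}. In both cases the first estimate of Lemma~\ref{lem:cf} completes the proof.
\end{proof}

\subsection{Asymptotics with a random boundary}
\begin{prop}\label{prop:main}
For each $s>0$ there exists $\cA_s\in(0,\infty)$ such that, for each $(\kappa_0,\mu_0)\ne(0,0)$ and under the scaling~\eqref{eq:ray},
\[
L^\gamma\,\E[M^s]\ \to\ \cC(\kappa_0,\mu_0)\cdot\cA_s\quad\text{as }L\to\infty .
\]
\end{prop}
\begin{proof}
Let $Z_u:=\inf_{v\in[u,2u]}(S(v)-v)$ and
\[
\Bad_u:=\{|Z_u|\le u^{1/10}\}\cup\{\min(S_+(u),S_-(u))\le u^{1/10}\}\cup\Reg_{2u}^c\ \in\ \cF_{4u}.
\]
The variable $Z_u-S_+(u)$ is independent of $S_+(u)$. Hence~\eqref{eq:density} and Lemma~\ref{lem:reg} give $\P[\Bad_u]\le Cu^{-9/10}$. With $\delta:=\frac9{20}-\gamma>0$, it follows from~\eqref{eq:survE} that
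\begin{equation}\label{eq:badsum}
\textstyle\sum_{u\ge r}\P[\Bad_u\cap\Surv_{4u}]\le Cr^{-\delta}L^{-\gamma}.
\end{equation}

\smallskip\noindent\emph{Step 1: samples outside $\Surv_r$.} We have $\P[Z_u<0]\le\P[S_-(u)<2u]\le2u/b_-(u)$, and $b_-$ grows exponentially. Therefore, almost surely on $\Surv_r^c$ there is a largest $u\ge r$ with $Z_u<0$, and $\Surv_{4u}$ holds for this $u$. If $\Bad_u$ does not hold, then $S(v)-v<-u^{1/10}$ for some $v\in[u,2u]$. In this case~\eqref{eq:up}, \eqref{eq:yS} and Lemma~\ref{lem:reg} give $M^2\le\exp[-u^{1/10}+C\log^2u]$. Summing over $u$ and using~\eqref{eq:survE} and~\eqref{eq:badsum}, we obtain
\begin{equation}\label{eq:step1}
\E[M^s;\Surv_r^c]\le C_sr^{-\delta}L^{-\gamma}.
\end{equation}

\smallskip\noindent\emph{Step 2: samples in $\Surv_r$.} Let $\Good_r:=\Surv_r\setminus\bigcup_{u\ge r}\Bad_u$. By~\eqref{eq:badsum},
\begin{equation}\label{eq:good}
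\P[\Surv_r\setminus\Good_r]\le Cr^{-\delta}L^{-\gamma}.
\end{equation}
On $\Good_r$, each of $S(v)-v$, $S_+(v)$ and $S_-(v)$ is at least $(v/2)^{1/10}$ for all $v\ge r$. By~\eqref{eq:yS},
\[
y_+(v)+y_-(v)-v=\inf_{a,b\in[0,v]}\big[S_+(a)+S_-(b)+v-a-b\big].
\]
Suppose that $a\le b$; the other case is symmetric. The bracket is then at least $(S(a)-a)+(v-b)$, and also at least $S_-(b)-a$. Let $v$ be so large that $a_*:=\frac12(v/4)^{1/10}\ge r$. There are three cases:
\begin{itemize}
\item if $a\ge a_*$, the bracket is at least $(a_*/2)^{1/10}$;
\item if $a<a_*$ and $b\le v/2$, it is at least $v/2-a_*$;
\item if $a<a_*$ and $b>v/2$, it is at least $a_*$.
\end{itemize}
Together with Lemma~\ref{lem:reg}, this gives $p(e^{-v})\le\exp[-cv^{1/100}]$ for $v\ge v_0(r)$. For all $v\in\mathbb R$ we also have $p(e^{-v})\le(1+e^{-v})^{-1}$, since $Y_\pm\ge1$.

Thus, on $\Good_r$, the function $v\mapsto p(e^{-v})$ has an integrable deterministic majorant that is bounded away from $1$ and independent of $L$. By~\eqref{eq:low} and~\eqref{eq:local}, there are deterministic numbers $c(r)>0$ and $\varepsilon_r(n)$, independent of $L$, such that $\varepsilon_r(n)\to0$ as $n\to\infty$ and
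\begin{equation}\label{eq:step2}
M\ge c(r)\ \text{ on }\Good_r,\qquad|M^s-\cM_{n,n}^s|\le\varepsilon_r(n)\ \text{ on }\Good_r\cap\{\mathfrak m\ge n\}.
\end{equation}
Note that $\P[\mathfrak m<n]\le\P[\zeta_-\le T^-_{2n}]=O(n/L^2)$. Combining this with~\eqref{eq:survE} and~\eqref{eq:step1}--\eqref{eq:step2}, we get
\begin{equation}\label{eq:approx}
\limsup_{L\to\infty}L^\gamma\big|\E[M^s]-\E[\cM_{n,n}^s;\Surv_r]\big|\le C_sr^{-\delta}+Cr^\gamma\varepsilon_r(n).
\end{equation}

\smallskip\noindent\emph{Step 3: convergence of the local approximation.} Fix $n$ and $r$. For $u>r$, let $E_u$ be the event that $\sum_{j\le2n}|I^\pm_j|<u$ for both signs, and put
\[
G_u:=\cM_{n,n}^s\cdot\mathbf 1_{E_u}\cdot\mathbf 1\{S(u)<\infty\}\cdot\mathbf 1\{S(v)\ge v\text{ for all }v\in[r,u]\}.
\]
On $E_u$ we have $T_{2n}^\pm<\tau_\pm(u)$, so $G_u$ is $\cF_u$-measurable. Moreover, $\P[E_u^c]\le C_ne^{-cu}$ and $\P[S(u)=\infty]=O(u^2/L^2)$. Hence Proposition~\ref{prop:surv} and~\eqref{eq:density} give
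\begin{equation}\label{eq:step3}
\limsup_{L\to\infty}\big|L^\gamma\E[\cM_{n,n}^s;\Surv_r]-\cC\,\E[G_uh(S(u),u)]\big|\le C_nu^\gamma e^{-cu/2},
\end{equation}
where $G_uh$ is understood as $0$ if $S(u)=\infty$.

We claim that $\E[G_uh(S(u),u)]$ converges, as $L\to\infty$, to its value $\cA(r,n,u)$ at $\beta=\beta_c$, $\kappa=\mu=0$. As $\beta\downarrow\beta_c$, the density~\eqref{eq:pairs} converges pointwise, because $\xi_\beta$ is continuous and increasing in $\beta$. The Girsanov densities of the paths stopped at $\tau_\pm(u)$ tend to $1$, and $\P[\zeta_-\le\tau_-(u)]\to0$. By Scheff\'e's lemma, the joint law of these stopped paths and of the first $2n$ pairs on each side converges in total variation.

For almost every realization of these data, the times $T_j^\pm$, $j\le2n$, converge on $E_u$ as $\beta\downarrow\beta_c$. This follows by induction on $j$: right after a stopping time, a Brownian path takes values on both sides of its current position. The indicator of $E_u$ can fail to converge only if one of the sums $\sum_{j\le 2n}|I_j^\pm|$ equals $u$ at $\beta_c$. We exclude this by replacing, if necessary, the threshold $u$ in $E_u$ by a number in $(u-1,u)$ that is not an atom of this sum, which does not affect~\eqref{eq:step3}. Finally, $\cM_{n,n}$ is continuous, and $h(S(u),u)\le2S(u)^\gamma$ is uniformly integrable on $\{S(u)<\infty\}$. The claim follows.

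\smallskip\noindent\emph{Step 4: conclusion.} Choose $r$, then $n$, then $u$ large. By~\eqref{eq:approx} and~\eqref{eq:step3}, all limit points of $L^\gamma\E[M^s]/\cC(\kappa_0,\mu_0)$ are as close as we wish to the finite number $\cA(r,n,u)$, which does not depend on $(\kappa_0,\mu_0)$. Hence a finite limit $\cA_s$ exists and is the same for all $(\kappa_0,\mu_0)$.

By~\eqref{eq:surv} and~\eqref{eq:density}, $L^\gamma\P[\Surv_1]$ tends to a limit $c_0>0$. Since $\Surv_1\subset\Surv_r$, it follows from~\eqref{eq:good} and~\eqref{eq:step2} that $\cC\cA_s\ge c(r)^s(c_0-Cr^{-\delta})$. This is positive for large $r$.
\end{proof}

\subsection{Deterministic boundary}
\begin{proof}[Proof of Theorem~\ref{thm:average}]
Taking $(\kappa_0,\mu_0)=(1,0)$ in Proposition~\ref{prop:main} and using~\eqref{eq:kappa}, we obtain~\eqref{eq:spont} with $\cC_2=\cC(1,0)$.

Next, let $f(t):=\E[\cM^s_{n_-(t),\infty}]$. This function is non-increasing, and $\E[M^s]=\E f(\zeta_-)$. Since $n_-(t)\le m$ if and only if $T^-_{2m}\ge t$, we have
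\begin{equation}\label{eq:sandwich}
f(t)-\P[T^-_{2m}\ge t]\ \le\ \E[M_m^s]\ \le\ f(t)+\P[T^-_{2m}<t].
\end{equation}
At $\beta=\beta_c$, Proposition~\ref{prop:main} with $(\kappa_0,\mu_0)=(0,1)$ says that
\[
\alpha\int_0^\infty e^{-\alpha t}f(t)\,dt\ \sim\ \cC(0,1)\cA_s\,(2\alpha)^{\gamma/2}\quad\text{as }\alpha\downarrow0 .
\]
Karamata's Tauberian theorem for monotone densities~\cite[Section~XIII.5]{Fe} gives
\[
f(t)\sim\cC_1\cA_s\,(t/2)^{-\gamma/2},\qquad\cC_1:=\cC(0,1)/\Gamma(1-\tfrac\gamma2).
\]
Use $t=2m\varsigma^2(1+\varepsilon)$ on the left of~\eqref{eq:sandwich} and $t=2m\varsigma^2(1-\varepsilon)$ on the right. Both probabilities are $O_\varepsilon(1/m)$ by Chebyshev's inequality, and letting $\varepsilon\to0$ proves~\eqref{eq:crit}. By monotonicity in $m$ and in $\beta$, it follows that $M_\infty=0$ almost surely for $\beta\le\beta_c$.

The lower bound in~\eqref{eq:cross} follows from~\eqref{eq:crit} and~\eqref{eq:spont} by the same monotonicity. For the upper bound we can assume that $\beta$ is close to $\beta_c$ and that $L^{-1}:=\kappa(\beta)+m^{-1/2}$ is small. Increase $\beta$ until $\kappa=1/L$, take $(\kappa_0,\mu_0)=(1,1)$, and put $t:=\varsigma^2L^2\le\varsigma^2m$. Then $f(t)\le\E f(\zeta_-)/\P[\zeta_-\le t]\le CL^{-\gamma}$, and~\eqref{eq:sandwich} gives $\E[M_m^s]\le CL^{-\gamma}+C/m\le C'L^{-\gamma}$.
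\end{proof}

\section{Typical magnetization at criticality}\label{sc:typical}

In this section we use the comparison principle to replace the $m$ poles of $R_-$ by a bounded number of them. The sum~\eqref{eq:tree} is then dominated by its largest term.

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Put $\ell:=(2m\varsigma^2)^{1/2}$. By Donsker's theorem and the Skorokhod representation theorem, we can realize the potentials for different $m$ on one probability space so that, almost surely, $\ell^{-1}W^\pm_{\lfloor2mt\rfloor}\to B_\pm(t)$ locally uniformly. Here $B_\pm$ are independent standard Brownian motions. Define $y_\pm(v)$ for $v\in\mathbb R$ by~\eqref{eq:y}, with $\zeta_-=1$ and $\zeta_+=\infty$. Write $Y_-=Y_-^{(m)}$, $Y_+=Y_+^{(\infty)}$ and $R_\pm=1/(zY_\pm)$.

By the first estimate of Lemma~\ref{lem:cf}, uniformly on $\mathbb R$,
\begin{equation}\label{eq:g}
\ell^{-1}\log R_-(e^{-\ell v})\to g(v):=v-y_-(v)=\sup_{0\le a\le d^*}\big[\min(v,a)-S^\circ(a)\big],
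\end{equation}
where $S^\circ(a):=\overline B_-(\tau_-(a))$ and $d^*:=\max_{t\le1}d_-(t)$. Similarly,
\begin{equation}\label{eq:yplus}
\ell^{-1}\log Y_+(e^{-\ell v})\to y_+(v)\quad\text{locally uniformly}.
\end{equation}
To see this for $|v|\le v_1$, apply Lemma~\ref{lem:cf} with $n=km$, where $k>\tau_+^*(2v_1)$ is a fixed integer; then $\Sigma_n\ge e^{\ell v_1}$ for large $m$.

We now approximate $g$. For $0<a<a'$, the gambler's ruin formula gives $\P[S^\circ(a')\ne S^\circ(a)]=1-a/a'\le\log(a'/a)$. Hence the step function $S^\circ$ has on average at most $\log(a'/a)$ jumps in $[a,a']$. Let $\varepsilon<d^*$ be a negative power of $2$. Put $(h_1,v_1):=(0,\varepsilon)$. Let $h_2,\dots,h_N$ be the values of $S^\circ$ on $(\varepsilon,d^*]$, and let $v_2,\dots,v_N$ be the right endpoints of the intervals on which they are taken. The bound on the number of jumps shows that $\sum_\varepsilon\varepsilon N(\varepsilon)<\infty$ almost surely, so
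\begin{equation}\label{eq:epsN}
\varepsilon N(\varepsilon)\to0\quad\text{as }\varepsilon\to0 .
\end{equation}
The supremum over $a\le\varepsilon$ in~\eqref{eq:g} lies between $\min(v,0)$ and $\min(v,\varepsilon)$. Therefore the function $g_\varepsilon(v):=\max_{i\le N}[\min(v,v_i)-h_i]$ satisfies $|g_\varepsilon-g|\le\varepsilon$. Set
\[
\widetilde R(z):=\sum_{i=1}^N\frac{e^{-\ell h_i}}{z+e^{-\ell v_i}}\ \in\ \cR_0 .
\]
Then $\frac12\le e^{-\ell g_\varepsilon(v)}\widetilde R(e^{-\ell v})\le N$. By~\eqref{eq:g}, we have $e^{-2\varepsilon\ell}\widetilde R\le R_-\le e^{2\varepsilon\ell}\widetilde R$ for large $m$, and Proposition~\ref{prop:compare} gives
\begin{equation}\label{eq:reduce}
|\log M_m-\log\cM(\widetilde R,R_+)|\le2\varepsilon N\ell .
\end{equation}

For the pair $(\widetilde R,R_+)$, formula~\eqref{eq:K} reads
\[
K_{ij}=\frac\ell{2\pi}\int_{\mathbb R}\frac{q_j(e^{-\ell v})\,dv}{\cosh(\frac12\ell(v-v_i))},\qquad0\le q_j\le1,
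\]
and $p/(1-p)=\widetilde R/Y_+$. By~\eqref{eq:yplus} and Laplace's method, $-\ell^{-1}\log K_{ij}\to k_{ij}$, where
\begin{align*}
k_{i0}&:=\min\nolimits_v\big[\tfrac12|v-v_i|+(g_\varepsilon(v)-y_+(v))_+\big],\\
k_{ij}&:=\min\nolimits_v\big[\tfrac12|v-v_i|+\max\{g_\varepsilon(v),y_+(v)\}-\min(v,v_j)+h_j\big],\qquad j\ge1 .
\end{align*}
The sum~\eqref{eq:tree} now has a fixed number of positive terms, and so
\[
-\ell^{-1}\log\cM(\widetilde R,R_+)\ \to\ \Xi_\varepsilon:=\min_{f\ \mathrm{forest}}\ \sum_{i=1}^Nk_{i,f(i)} .
\]
By~\eqref{eq:epsN} and~\eqref{eq:reduce}, the limit $\Xi:=\lim_{\varepsilon\to0}\Xi_\varepsilon$ exists and is finite, and $-\ell^{-1}\log M_m\to\Xi$ almost surely. By construction, $\Xi$ is a function of $(B_+,B_-)$ only.

It remains to prove that $\Xi>0$. By~\eqref{eq:up} and~\eqref{eq:yS}, we have $2\Xi\ge\sup_{v\ge0}(v-y_+(v)-y_-(v))\ge\Delta$, where $\Delta$ is computed with $\zeta_-=1$. The quantity $\Delta$ is non-decreasing in $\zeta_-$. If it vanished with positive probability for $\zeta_-=1$, it would therefore do so for an independent exponential time $\zeta_-$ as well. This would contradict Proposition~\ref{prop:surv}.
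\end{proof}

\end{document}
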